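# Bounded disk algebras from conformal nets and their states on Schottky manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every conformal net with discrete spectrum in dimension $d\ge3$ determines a conformally flat $d$-disk algebra whose products are contractions for the Hilbert space norm once the disks are small. The required smallness does not depend on the theory. In particular, all operator product coefficients of all such theories obey one exponential bound. Under the trace class condition, sewing converges with arbitrary insertions on Schottky manifolds of every genus whose necks exceed an absolute length, and it defines states on the left Kan extension. The proofs rest on the hypercontractivity of dilations, which we derive from relative entropy on light cones.

## Introduction

Conformally flat factorization homology, introduced by Moriwaki [Mo1], passes from the local operations of a conformal field theory to invariants of conformally flat manifolds. Let $d\ge3$, let $\mathbb D\subset\mathbb R^d$ be the open unit ball, and put $G_E=\mathrm{SO}^+(d+1,1)$. The local datum is an algebra $(A,\rho)$ over the operad

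$$\mathbb{CE}_d(n)=\{(f_1,\dots,f_n)\in G_E^n\mid f_i\mathbb D\subset\mathbb D,\ \ f_i\overline{\mathbb D}\cap f_j\overline{\mathbb D}=\emptyset\ \ (i\ne j)\},$$

and the global invariant is the left Kan extension $\mathrm{Lan}_A(M)$.

The example in [Mo1] is the free scalar field. Its products do not all extend to the Hilbert space completion, and the only closed manifold on which a partition function is obtained there is the sphere. This leaves two questions. How much of the boundedness postulated in Segal's axioms holds for a general theory with $d\geq3$? Does the local theory determine correlation functions on other manifolds? We address both for all theories given by conformal Haag–Kastler nets.

For chiral theories in two dimensions, Henriques and Tener construct a vertex operator algebra and a genus zero functorial theory from a conformal net [HT1, HT2]. They use the Virasoro algebra, which is not available here. The two-dimensional disk operad and the algebraic side of the higher-dimensional theory are studied in [Mo2, Mo3].

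In the conformal bootstrap, operator product coefficients are controlled when two of the three operators are fixed [PRER], and theory-independent bounds are known for a light scalar [CR]. Coefficients with three heavy operators govern the genus two partition function, whose asymptotics are studied in [BLOS] on the assumption that it exists. We know of no earlier general bound for these coefficients when $d\ge3$.

### 0.1. Boundedness of the products

Let $\mathcal A$ be a conformal net on a Hilbert space $\mathcal H$, with conformal Hamiltonian $H$. Assume that $e^{-H}$ is compact, and let $V$ be the span of the eigenvectors of $H$. Each $v\in V$ will define a pointlike field $\Phi(v)$.

**Theorem A.** *The Euclidean correlation functions of these fields define a $\mathbb{CE}_d$-algebra $(A,\rho)$ with $V\subset A\subset\mathcal H$. There are a constant $\kappa_d$ depending only on $d$ and an absolute constant $K$ with the following properties.*

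1. *Let $|x_i|\le\frac12$ and $|x_i-x_j|\ge\sigma$ for $i\ne j$, where $\sigma\le1$. Let $f_i(x)=r_ix+x_i$ with $r_i<(\sigma/2n)^{\kappa_d}$. Then*
$$\|\rho_n(f_1,\dots,f_n)(a_1,\dots,a_n)\|\le\|a_1\|\cdots\|a_n\|\qquad(a_i\in A).$$
*If $e^{-tH}$ is trace class for all $t>0$, this product extends to a bounded operator $\mathcal H^{\hat\otimes n}\to\mathcal H$.*
2. *For unit eigenvectors $u,v,w$ with eigenvalues $E_u,E_v,E_w$,*
$$|\langle u,\Phi(v)w\rangle|\le K^{E_u+E_v+E_w}.$$

For scalar primaries, $\langle u,\Phi(v)w\rangle$ is $2^{E_v}$ times the usual operator product coefficient. A power of $n$ is necessary in (1), since for the free scalar the obstruction of [Mo1, §2.6] forces $n$ equal radii to be $O(n^{-1/(d-2)})$. Thus no net behaves worse than the free scalar, up to the value of the exponent.

### 0.2. States on Schottky manifolds

A *state* on $M$ is a family of multilinear forms on $A$, indexed by the conformal embeddings of finitely many closed disks into $M$, and compatible with $\rho$ and with permutations. It is the same as a linear functional on $\mathrm{Lan}_A(M)$ [Mo1, §3.1].

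Call balls $B_{r_i}(x_i)$ *$\epsilon$-separated* if the balls $B_{r_i/\epsilon}(x_i)$ have disjoint closures. Take a connected trivalent graph of genus $g\geq2$. At each vertex take a copy of $S^d$ with three $\epsilon$-separated balls removed, and glue the boundary spheres along the edges by orientation-preserving Möbius maps. We call the result an *$\epsilon$-Schottky manifold*. It is diffeomorphic to $\#_g(S^1\times S^{d-1})$.

**Theorem B.** *There is an absolute constant $\epsilon_0>0$ with the following property. Suppose that $e^{-tH}$ is trace class for all $t>0$, and let $M$ be an $\epsilon_0$-Schottky manifold of any genus. Then the sewing series converge absolutely for arbitrary insertions and define a state of $A$ on $M$.*

*If all necks are lengthened by $s\ge0$, the partition function of the resulting manifold $M_s$ is real analytic in $s$ and tends to $1$ as $s\to\infty$. In particular, $\mathrm{Lan}_A(M_s)\ne0$ for all but finitely many $s$.*

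We do not determine the optimal constants or compare different graphs describing the same manifold. The algebra $A$ is an algebra in vector spaces, and we do not construct a Hilbert space filtration in the sense of [Mo1, §1.4]. The bounded local operators of the net are essential to the proofs.

### 0.3. Relative entropy on light cones

The dilations of a double cone act on its algebra as a Markov semigroup with generator $H$. We prove a logarithmic Sobolev inequality for this semigroup, and deduce hypercontractivity in the manner of Nelson and Gross [Ne, Gr]. An entropy–energy bound for localized states is due to Longo [Lo], but we need arbitrary states.

Our starting point is the strong superadditivity of relative entropy on a light cone, found by Casini, Teste and Torroba [CTT] and rederived by Ceyhan and Faulkner [CF]. It compares a thin diamond with a small round one. To compare a round diamond with a much thinner one, we first reflect the state by the modular conjugation. The two comparisons together force the entropy to decay under dilations. Both need a direction transverse to a null plane, which is where $d\ge3$ enters.

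Section 1 proves the entropy inequality. Section 2 constructs $A$ and proves Theorem A, and Section 3 proves Theorem B. Appendix A collects the facts on $L^p$-spaces.

## Notations

- $T_x$, $r^D$: translation by $x$ and dilation by $r$.
- $\mathbb G_d$, $Q$: the stabilizers in $G_E$ of $\mathbb D$ and of $0$.
- $\Gamma$: the open forward light cone.
- $O_r=\{|t|+|\vec x|<r\}$, and $O=O_1$.
- $\langle X\rangle_\psi=\langle\psi,X\psi\rangle$, in the sense of forms.
- $S_\psi(\mathcal N)$: Araki's relative entropy of $\psi$ with respect to the vacuum on $\mathcal N$.
- $\Pi_E$: the spectral projection of $H$ for $[0,E]$.
- $\mathcal L^p$, $\|\cdot\|_p$: the spaces and norms of Appendix A.
- *Absolute* means independent of the net and of $d$.

## 1. Relative entropy and conformal energy

In Section 1.1 we state the results that we quote. Section 1.2 proves a covering inequality, and Section 1.3 applies it in two geometries. Section 1.4 derives the logarithmic Sobolev inequality. The spectrum of $H$ is arbitrary in this section.

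### 1.1. Conformal nets and half-sided translations

Let $G$ be the identity component of the conformal group of the cylinder $\mathbb R\times S^{d-1}$, which contains Minkowski space. A *diamond* is an image of $O$ under $G$. Examples are the double cone $O(p,q)$ with past tip $p$ and future tip $q$, the cone $q+\Gamma$, and the spacelike complement $R'$ of a diamond $R$.

**Definition 1.1.** A *conformal net* is an isotonous, additive and local family of von Neumann algebras $\mathcal A(R)$, indexed by diamonds and covariant under a unitary representation $U$ of $G$. We require that $H=\frac12(P_0+K_0)\ge0$ and that $\ker H=\mathbb C\Omega$, with $\Omega$ a cyclic unit vector.

By [BGL], $\Omega$ is cyclic and separating for each $\mathcal A(R)$, we have $\mathcal A(R)'=\mathcal A(R')$, and the modular groups act geometrically. For $\Gamma$ they act by dilations.

Put $\mathcal M=\mathcal A(O)$, with modular data $\Delta,J$ and natural cone $\mathcal P$. Then $J\mathcal A(R)J=\mathcal A(jR)$, where $j(t,\vec x)=(-t,\vec x)/(\vec x^2-t^2)$. Write $\hat B=\Delta^{1/4}B\Omega$, and let $\delta_t$ be the endomorphism of $\mathcal M$ given by dilation by $e^{-t}$. By [BDL, §3],

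$$\widehat{\delta_t(B)}=e^{-tH}\hat B\qquad(B\in\mathcal M,\ t\ge0).\tag{1.1}$$

Every self-adjoint generator $X$ of $U$ satisfies $\pm X\le CH$ and $\|X\psi\|\le C\|(1+H)\psi\|$, with $C$ depending only on the Lie algebra element.

A *half-sided translation* of an algebra $\mathcal N$ is a group $W(a)=e^{iaP}$ with $P\geq0$ that fixes $\Omega$ and satisfies $\mathcal N_a:=W(a)\mathcal NW(-a)\subset\mathcal N$ for $a\ge0$. Borchers' theorem [Bo] gives

$$\Delta_{\mathcal N}^{-it}W(a)\Delta_{\mathcal N}^{it}=W(e^{2\pi t}a).\tag{1.2}$$

Conversely, let $\Omega$ be cyclic for a subalgebra $\mathcal N_1$ with $\Delta_{\mathcal N}^{-it}\mathcal N_1\Delta_{\mathcal N}^{it}\subset\mathcal N_1$ for $t\ge0$. Then $\mathcal N_1$ arises from a half-sided translation [Wi, AZ]. Any group that fixes $\Omega$, satisfies (1.2) and carries $\mathcal N$ to $\mathcal N_1$ at $a=1$ obeys

$$\Delta_{\mathcal N_1}^{-it}\Delta_{\mathcal N}^{it}=W(1-e^{2\pi t}),\tag{1.3}$$

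so it equals this half-sided translation.

**Theorem 1.2** ([CF, Lemmas 1–3 and Corollary 1]). *Let $W$ be a half-sided translation of $\mathcal N$, and let $\psi$ be a unit vector with $\langle P\rangle_\psi<\infty$. Put $S(a)=S_\psi(\mathcal N_a)$. In (1) and (2), assume that $S_\psi(\mathcal N)$ and $S_\psi(\mathcal N')$ are finite.*

1. *The entropies of $\mathcal N_a$ and $\mathcal N_a'$ are finite for all $a$, and $0\le S(a)-S(b)\le2\pi(b-a)\langle P\rangle_\psi$ for $a\le b$.*
2. *There are vectors $\psi_s$, depending only on $\mathcal N$, $\Omega$ and $\psi$, that induce the same state as $\psi$ on $\mathcal N$. They satisfy $S_{\psi_s}(\mathcal N')=S_\psi(\mathcal N')$ and $\langle P\rangle_{\psi_s}<\infty$. If $S'(0)$ exists, then $2\pi\langle P\rangle_{\psi_s}\to-S'(0)$ as $s\to\infty$.*
3. *The representative $\xi$ of $\psi|_{\mathcal N}$ in the natural cone satisfies $\langle P\rangle_\xi\le2\langle P\rangle_\psi$.*

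By complex conjugation, the same holds for groups $e^{-iaP}$.

The diamonds with a given future tip are carried by an element of $G$ to the cones $q+\Gamma$. Hence moving one tip of a diamond in a causal direction is a half-sided translation. Write $S_\psi(R)=S_\psi(\mathcal A(R))$. Call a unit vector *admissible* if $\langle H\rangle_\psi$, $S_\psi(R)$ and $S_\psi(R')$ are finite for one diamond $R$. Any two diamonds are joined by finitely many moves of a tip. By Theorem 1.2(1), all diamonds then have finite entropy, and

$$|S_\psi(R_1)-S_\psi(R_2)|\le C(R_1,R_2)\langle H\rangle_\psi,\tag{1.4}$$

with a locally bounded constant. In the rest of Section 1 all tips lie in the closure of a fixed subspace $\mathbb R^{1,2}$. For this reason the constants do not depend on $d$.

**Lemma 1.3.** *Let $\xi\in\mathcal P$ represent $\psi|_{\mathcal M}$. Then $\langle H\rangle_\xi\le2\langle H\rangle_\psi$. If $\psi$ is admissible, so is $\xi$, and*
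$$\langle H\rangle_\xi\le S_\psi(O_2)-S_\psi(O).$$

*Proof.* The tips of $O$ are moved by the generators $K_\pm$ that act on the time axis as $(t\pm1)^2\partial_t$. Since $K_++K_-=4H$, Theorem 1.2(3) gives the first claim. As $J\xi=\xi$, we have $S_\xi(O')=S_\xi(O)$, which gives admissibility.

Let $R_a\supset O$ be obtained by flowing the future tip with $K_+$ for a time $a\le\frac16$. Then $R_a\subset O_2$. Apply Theorem 1.2(2) to $\mathcal A(R_a)$, and then Theorem 1.2(3) to $\mathcal M$ and the vectors $\psi_s$. This gives $\pi\langle K_+\rangle_\xi\le\partial_aS_\psi(R_a)$ for almost every $a$. Integrating,
$$\langle K_+\rangle_\xi\le\tfrac6\pi\bigl(S_\psi(O_2)-S_\psi(O)\bigr).$$
The same bound holds for $K_-$. ∎

### 1.2. Cuts of a light cone

For a finite nonempty set $F\subset\overline\Gamma\cap\mathbb R^{1,2}$, put
$$\mathcal N_F=\bigvee_{q\in F}\mathcal A(q+\Gamma),\qquad\gamma_F(\nu)=\min_{q\in F}(q^0-\vec q\cdot\nu)\quad(\nu\in\mathbb R^2,\ |\nu|\le1).$$
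We have $\gamma_{F+F'}=\gamma_F+\gamma_{F'}$ and $\gamma_{F\cup F'}=\min(\gamma_F,\gamma_{F'})$. So the differences $\gamma_F-\gamma_{F'}$ form a vector lattice $\mathcal G$.

**Proposition 1.4.** *There is a unitary representation $W$ of $\mathcal G$ such that the algebras $\mathcal N(\gamma)=W(\gamma)\mathcal A(\Gamma)W(\gamma)^*$ satisfy $\mathcal N(\gamma_F)=\mathcal N_F$. For $\eta\ge0$, the group $W(a\eta)=e^{iaP_\eta}$ is a half-sided translation of every $\mathcal N(\gamma)$, and $P_\eta\le(\max\eta)P_0$.*

*Proof.* Dilations by factors at least $1$ map $\mathcal N_F$ into itself. So there is a half-sided translation $W_F$ of $\mathcal A(\Gamma)$ with $\mathrm{Ad}\,W_F(a)\,\mathcal A(\Gamma)=\mathcal N_{aF}$ for $a>0$.

By (1.2) and (1.3), a common half-sided translation of $\mathcal A(\Gamma)$ and $\mathcal N_F$ commutes with $W_F$. This applies first to the spacetime translations. Therefore
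$$\mathrm{Ad}\,W_F(a)\,\mathcal N_{F'}=\mathcal N_{aF+F'}\subset\mathcal N_{F'}.$$
It then applies to $W_F$ and $\mathcal N_{F'}$, so $W_F$ and $W_{F'}$ commute. By uniqueness, $W_FW_{F'}=W_{F+F'}$.

In particular $\mathcal N_F=\mathcal N_{(F+\dots+F)/n}$. By continuity, $\mathcal N_F$ contains $\mathcal A(q+\Gamma)$ for all $q$ in the convex hull of $F$. If $\gamma_F\ge\gamma_{F'}$, then $F\subset\mathrm{conv}(F')+\overline\Gamma$ by the separation theorem, so $\mathcal N_F\subset\mathcal N_{F'}$.

It follows that $W(\gamma_F-\gamma_{F'})=W_F(1)W_{F'}(1)^*$ is well defined and that $\mathcal N(\gamma)$ decreases in $\gamma$. For $\eta\ge0$ the group $W(a\eta)$ satisfies (1.2). Hence $\mathcal N(\eta)\subset\mathcal A(\Gamma)$ is half-sided modular, and $P_\eta\ge0$ by uniqueness. Finally, the constant function $1$ gives the time translation, so $P_\eta+P_{b-\eta}=bP_0$ for $b=\max\eta$. ∎

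**Proposition 1.5.** *Let $\psi$ be admissible, and write $S(q)=S_\psi(q+\Gamma)$. Suppose that $q_1,\dots,q_n$ and $q_-$ lie in $q_++\overline\Gamma$, and that $\frac12(q_i+q_j)\in q_-+\overline\Gamma$ for $i\ne j$. Then*
$$\frac1n\sum_iS(q_i)\le S(q_-)+\frac1n\bigl(S(q_+)-S(q_-)\bigr).\tag{1.5}$$

*Proof.* Write $S(\gamma)=S_\psi(\mathcal N(\gamma))$. Since $\gamma$ is bounded, $\mathcal N(\gamma)$ and its commutant lie in diamond algebras and have finite entropy. Following [CF], we claim that for $\gamma\le\gamma'$ and $\eta\ge0$,
$$S(\gamma')-S(\gamma'+\eta)\le S(\gamma)-S(\gamma+\eta).\tag{1.6}$$

Take the vectors $\psi_s$ of Theorem 1.2(2) for $\mathcal N(\gamma+a\eta)$. They have finite energy for every $P_\zeta$ with $\zeta\geq0$. By Theorem 1.2(1), their entropies on $\mathcal N(\gamma'+a\eta)$ and its commutant are finite. They agree with $\psi$ on $\mathcal N(\gamma'+a\eta)$, so for almost every $a$,
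$$-\partial_aS(\gamma'+a\eta)\le2\pi\langle P_\eta\rangle_{\psi_s}\longrightarrow-\partial_aS(\gamma+a\eta).$$
Integrating over $[0,1]$ proves (1.6).

Let $\gamma_i$ and $\gamma_\pm$ be the affine functions of the points $q_i$ and $q_\pm$. Put $\eta_i=\max(\gamma_--\gamma_i,0)$. By the midpoint condition, at most one $\eta_i$ is nonzero at each $\nu$. Hence $\gamma_--\sum\eta_i\ge\gamma_+$. Subtract the $\eta_i$ one at a time and use (1.6) to get
$$S(\gamma_+)-S(\gamma_-)\ge\sum_i\bigl(S(\gamma_--\eta_i)-S(\gamma_-)\bigr)\ge\sum_i\bigl(S(\gamma_i)-S(\gamma_-)\bigr).\qquad∎$$

### 1.3. Two mean value inequalities

For a unit vector $\nu\in\mathbb R^2$ and $\ell\ge w>0$, put
$$R(\ell,w,\nu)=O(-q,0),\qquad q=\tfrac\ell2(1,\nu)+\tfrac w2(1,-\nu).$$
Let $R(r)=R(r,r,\nu)$ be the round diamond of height $r$.

**Lemma 1.6.** *Let $\nu_1,\dots,\nu_n$ be equally spaced on the circle, with $n\geq2$, and let $n^2w\le\ell$. For admissible $\psi$,*
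$$\frac1n\sum_iS_\psi(R(\ell,w,\nu_i))\le\frac1nS_\psi(R(\ell))+\Bigl(1-\frac1n\Bigr)S_\psi(R(n^2w)).$$

*Proof.* Up to a spatial reflection, an element of $G$ carries $O(-q,0)$ to $q/q^2+\Gamma$. The apexes become
$$q_i=(1/\ell,0)+\tfrac12(1/w-1/\ell)(1,\nu_i),\qquad q_+=(1/\ell,0),\qquad q_-=(1/n^2w,0).$$
We have $|\nu_i+\nu_j|\le2\cos(\pi/n)$ and $1-\cos(\pi/n)\ge2/n^2$. So Proposition 1.5 applies. ∎

Now use coordinates $(x^+,x^-,y)$, with metric $dx^+dx^--dy^2$. Write $I_+\times I_-$ for the diamond whose tips are the past and future corners of this rectangle in the plane $y=0$. For an integer $a\ge1$, put $u=1/(128a^3)$ and $y_i=i/4a$, and define
$$R_i=O\bigl((-\tfrac12,-u,y_i),(\tfrac12,0,y_i)\bigr)\subset O\quad(1\le i\le a),\qquad R_*=(0,1/a)\times(-\tfrac12,-\tfrac13).$$

**Lemma 1.7.** *There is an absolute $\delta_0\in(0,1)$ such that, for all $a$ and all admissible $\psi$,*
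$$\frac1a\sum_iS_\psi(R_i)\le\delta_0S_\psi(R_*)+(1-\delta_0)S_\psi(O_2).$$

*Proof.* Let $\xi$ be as in Lemma 1.3. The diamonds $(p+\Gamma)\cap\{x^-<0\}$ have a common future tip. The conformal map
$$(x^+,x^-,y)\mapsto(x^+-y^2/x^-,\,-1/x^-,\,y/x^-)$$
carries them to forward cones. For $p=(b,-w,y_0)$, the coordinates of the new apex are, up to a factor $2$ in the linear term, the coefficients of the polynomial $b+(y-y_0)^2/w$. The cone $\overline\Gamma$ corresponds to the nonnegative polynomials.

Consider the three kinds of polynomials
$$-\tfrac12+(y-y_i)^2/u,\qquad-1+y^2,\qquad a+y^2.$$
The diamond of the first contains $R_i$. The other two give $R_+=(-1,\infty)\times(-1,0)$ and $R_-=(a,\infty)\times(-1,0)$. Since $u\le\frac12$ and $|y_i|\le\frac14$, the first polynomial is at least $y^2-\frac58$. The mean of two distinct polynomials of the first kind is at least
$$y^2-\tfrac58+(y_i-y_j)^2/4u\ge y^2+a.$$
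So Proposition 1.5 applies to $\xi$.

The diamonds $R_\pm$ differ by a null translation of length $a+1$. Thus (1.5) and Theorem 1.2(1) give
$$\frac1a\sum_iS_\psi(R_i)=\frac1a\sum_iS_\xi(R_i)\le S_\xi(R_-)+C\langle H\rangle_\xi,$$
with $C$ independent of $a$.

Enlarge $R_-$ to $(a,\infty)\times(-3,0)$, and move its future tip from $x^-=0$ to $x^-=-2$. This takes time $\frac23$ under the vector field
$$(x^-+3)^2\partial_-+(x^-+3)\,y\,\partial_y+y^2\partial_+,$$
which does not depend on $a$. The resulting diamond $(a,\infty)\times(-3,-2)$ is $jR_*$, because $j$ acts on the plane $y=0$ by $x^\pm\mapsto1/x^\pm$. Since $J\xi=\xi$ and $R_*\subset O$, we obtain
$$S_\xi(R_-)\le S_\psi(R_*)+C\langle H\rangle_\xi.$$

Let $\bar S$ be the left side of the lemma. By Lemma 1.3 and $\bar S\le S_\psi(O)$, the two estimates give
$$\bar S\le S_\psi(R_*)+C_1\bigl(S_\psi(O_2)-\bar S\bigr)$$
with an absolute $C_1>0$. Take $\delta_0=1/(1+C_1)$. ∎

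### 1.4. The logarithmic Sobolev inequality

**Theorem 1.8.** *There is an absolute $C_0$ such that $S_\psi(O)\le C_0\langle H\rangle_\psi$ for every unit vector $\psi$.*

*Proof.* **Reduction.** Take $B$ in the algebra of a diamond with closure in $O'$, and smear it under $e^{itH}$ with a test function $f$ of small support. The resulting vectors are $\hat f(H)B\Omega$. Their span is a core for $H$, because the vectors $B\Omega$ are dense. By lower semicontinuity of entropy, we may therefore assume that the state of $\psi$ on $\mathcal M$ is dominated by a multiple of the vacuum state.

By Lemma 1.3 we may also assume that $\psi\in\mathcal P$. Then $\psi$ is admissible. Put $S_*=S_\psi(O)<\infty$.

Let $\bar S(R)$ be the average of $S_\psi(R+x)$ over the Euclidean ball $|x|\le\frac14$ in $\mathbb R^{1,2}$, and put $\sigma(r)=\bar S(R(r))$. For small diamonds near the origin, translation by $h$ changes $\bar S$ by at most $C|h|S_*$.

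We have $\sigma(r)\to0$ as $r\to0$. Indeed, on a diamond centred at $x$ and normalized to $O$, the dominated state has the form $B\mapsto\langle f,\hat B\rangle$ with $\langle\Omega,f\rangle=1$. By (1.1) and (A.3), the entropy of the diamond shrunk by $e^{-t}$ is at most $\log\|e^{-tH}f\|^2$. This tends to $0$, and dominated convergence applies.

**A recursion for $\sigma$.** Transform Lemma 1.7 by
$$(x^+,x^-,y)\mapsto(rx^+,\,rx^-/u,\,ry/\sqrt u),$$
followed by a rotation and a translation. Each $R_i$ becomes a translate of $R(r)$. Put $\ell=512a^3r$. The diamond $O_2$ becomes a translate of $R(\ell,4r,\nu)$, and $R_*$ lands inside a translate of $R(\ell,r/a,\nu)$. Averaging over translations gives, for every $\nu$,
$$\sigma(r)\le\delta_0\bar S(R(\ell,r/a,\nu))+(1-\delta_0)\bar S(R(\ell,4r,\nu))+C_arS_*.$$

Now average over $\nu_1,\dots,\nu_n$ and use Lemma 1.6. For $a\ge n$ and $r\le r_0(a)$ we get
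$$\sigma(r)\le\sum_{k=1}^3p_k\,\sigma(\lambda_kr)+C_arS_*,\tag{1.7}$$
where
$$p=\bigl(\tfrac1n,\ (1-\tfrac1n)\delta_0,\ (1-\tfrac1n)(1-\delta_0)\bigr),\qquad\lambda=(512a^3,\ n^2/a,\ 4n^2).$$

Fix $n\ge12/\delta_0$. Then
$$\sum_kp_k\log\lambda_k\le-\tfrac{\delta_0}4\log a+\log(2048n^2).$$
Fix $a$ so that this is negative. There are then $\beta,\eta\in(0,1)$ with $\sum p_k\lambda_k^\beta=1-\eta$.

**Decay.** Choose $C_2$ with $C_2r_0^\beta\ge1$ and $\eta C_2\ge2C_a$. Put $F(r)=\sigma(r)-C_2r^\beta S_*$ for $0<r\le\lambda_1r_0$. For $r\ge r_0$ we have $F(r)\le0$. For $r\le r_0$, (1.7) gives
$$F(r)\le\sup F-\tfrac12\eta C_2r^\beta S_*.$$
Since $F(r)\to0$ as $r\to0$, the supremum cannot be positive. So $\sigma(r)\le C_2r^\beta S_*$.

For an absolute $r$ and some $|x|\le\frac14$, we therefore have $S_\psi(R(r)+x)\le S_*/2$. By (1.4), $S_*\le S_*/2+C\langle H\rangle_\psi$. ∎

## 2. The disk algebra of a conformal net

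Section 2.1 turns Theorem 1.8 into norm estimates. In Sections 2.2 and 2.3 we construct the fields and the algebra $A$, and in Section 2.4 we prove Theorem A. From Lemma 2.4 on, $e^{-H}$ is assumed to be compact.

### 2.1. Hypercontractivity

**Lemma 2.1.** *Let $m>0$ and $e^{2t/C_0}\ge2m+2$. For all $x\in\mathcal H$ and $\lambda\ge1$ there is $B\in\mathcal M$ with*
$$\|B\|\le2\lambda\|x\|,\qquad\|e^{-tH}x-\hat B\|\le6\lambda^{-m}\|x\|.$$

*Proof.* For a unit vector $y\in\mathcal P$, Jensen's inequality gives
$$\langle\Omega,y\rangle=\langle y,\Delta_{\Omega,y}^{1/2}y\rangle\ge e^{-S_y(O)/2}.$$
By (1.1), $e^{-tH}$ preserves $\mathcal P$. For $0\neq y\in\mathcal P$, Theorem 1.8 then shows that $F(t)=\log(\|e^{-tH}y\|/\langle\Omega,y\rangle)$ satisfies $F'\le-2F/C_0$. Hence
$$\|e^{-tH}y\|\le\|y\|^\vartheta\langle\Omega,y\rangle^{1-\vartheta},\qquad\vartheta=e^{-2t/C_0}.$$

Let $x\in\mathcal P$ be a unit vector and put $y=e^{-tH}x$. Let $r$ be the positive part of $y-\lambda\Omega$ in the self-dual cone $\mathcal P$. Then $\mu:=\langle r,y\rangle=\|r\|^2+\lambda\langle\Omega,r\rangle$, and
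$$\mu\le\|e^{-tH}r\|\le\mu^{\vartheta/2}(\mu/\lambda)^{1-\vartheta}.$$
So $\|r\|\le\mu^{1/2}\le\lambda^{1-1/\vartheta}\le\lambda^{-2m-1}$. Lemma A.1 gives $B$ with $\|B\|\le\lambda$ and $\|y-\hat B\|\le3\lambda^{-m}$.

A general $x$ is a combination of four vectors of $\mathcal P$, with unimodular coefficients, whose norms add up to at most $2\|x\|$. ∎

**Proposition 2.2.** *For $2\le p<\infty$ and $e^{2t/C_0}\ge2p+2$, the map $e^{-tH}:\mathcal H\to\mathcal L^p$ has norm at most $26$. There is an absolute $C$ such that the same bound holds for $e^{-sH}:\mathcal H\to\mathcal L^q$ whenever $p\ge4$, $\frac1q=\frac12-\frac1p$ and $s\ge C/p$.*

*Proof.* Let $\|x\|=1$. Apply Lemma 2.1 with $m=p$ and $\lambda=2^k$ to get operators $B_k$. By (A.1), $\|\hat B_{k+1}-\hat B_k\|_p\le12\cdot2^{-k}$. Also $\|\hat B_0\|_p\le2$. Summing proves the first claim.

The second claim follows by Stein interpolation between the case $p=4$ and the unitaries $e^{isH}$ on $\mathcal H$. ∎

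**Proposition 2.3.** *There is an absolute $\kappa$ such that, for $0<s\le\frac12$, $t\ge\kappa\log(1/s)$ and $B\in\mathcal M$,*
$$\|e^{-sH}\delta_t(B)e^{-sH}\|\le\|\hat B\|.$$

*Proof.* Take $p=\max(4,C/s)$. Then (A.2) and Proposition 2.2 give the inequality with an extra factor $26^3$. This factor is the same for all nets. Apply the inequality to $B^{\otimes n}$ in the net $\mathcal A^{\otimes n}$, and take $n$-th roots. ∎

**Lemma 2.4.** *The space $V$ is dense in $\mathcal L^p$ for $p<\infty$.*

*Proof.* Suppose that a functional on $\mathcal L^p$ vanishes on $V$. By Proposition 2.2, it vanishes on $e^{-tH}\hat B$ for large $t$. The semigroup is contractive on $\mathcal L^\infty$ and self-adjoint on $\mathcal L^2$, so it is analytic on $\mathcal L^p$ by Stein's interpolation argument [St, Ch. III]. Thus the functional vanishes on $e^{-tH}\hat B$ for all $t>0$. By (A.1) it vanishes on $\hat B$, and these vectors are dense. ∎

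### 2.2. Pointlike fields

Let $v=e^{-tH}x$ with $t\ge\kappa\log(1/s)$, and choose $B_n$ with $\hat B_n\to x$. Define a sesquilinear form $\Phi(v)$ by
$$e^{-sH}\Phi(v)e^{-sH}=\lim_ne^{-sH}\delta_t(B_n)e^{-sH}.$$
By Proposition 2.3 and (1.1), the limit exists and does not depend on the choices. For $v\in V$,
$$\|e^{-sH}\Phi(v)e^{-sH}\|\le\|s^{-\kappa H}v\|\qquad(0<s\le\tfrac12).\tag{2.1}$$

Call an operator *smooth* if its orbit under $G$ is smooth in norm. Smooth operators preserve $\mathcal H^\infty=\bigcap_n\mathrm{Dom}\,H^n$.

**Lemma 2.5.** *For $v\in V$ there are an integer $k$ and smooth operators $Z_t\in\mathcal A(O_{e^{-t}})$ such that*
$$\|(1+H)^{-k}(\Phi(v)-Z_t)(1+H)^{-k}\|\le Ce^{-t}.$$
*Moreover $\|e^{tH}(\hat Z_t-v)\|\le7e^{-t}$, so $\hat Z_t\to v$ in every $\mathcal L^p$ with $p<\infty$.*

*Proof.* Let $v\in\Pi_E\mathcal H$. Lemma 2.1 with $m=1$ gives $B_t$ with
$$\|B_t\|\le Ce^{(2E+1)t},\qquad\|\hat B_t-e^{tH}v\|\le6e^{-t}.$$
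Shrink $B_t$ slightly and smear it over $G$. It becomes smooth, and the error is at most $7e^{-t}$. Put $Z_t=\delta_t(B_t)$.

The norm of $e^{-sH}(\Phi(v)-Z_t)e^{-sH}$ is at most $7e^{-t}$ for $s\ge e^{-t/\kappa}$. For smaller $s$, (2.1) and the bound on $\|B_t\|$ show that it is at most $Ce^{-t}s^{-\kappa(2E+2)}$. Now write $(1+H)^{-k}$ as a Laplace transform of $e^{-sH}$, with $k>\kappa(2E+2)$. ∎

Let $m_\zeta$ be the complexified modular flow of $O$, so that $U(m_{it})=\Delta^{it}$. For real $\zeta$ it acts on the Euclidean points $(i\tau,\vec x)$ as the rotation by $2\pi\zeta$ about the sphere $\{\tau=0,\ |\vec x|=1\}$. So $c=m_{1/4}$ belongs to $G_E$ and maps $\mathbb D$ onto the half-space $\{\tau>0\}$.

For $X$ in the complexified Lie algebra, put $\pi(X)=dU(\mathrm{Ad}(c)X)$. Under $\pi$, the dilation $r^D$ acts as $r^H$, the group $\mathrm{SO}(d)$ acts unitarily, and the special conformal generators lower $H$ by one. Thus $\pi$ integrates to a representation of $Q$ on each $\Pi_E\mathcal H$.

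**Proposition 2.6.** *The forms $\Phi(v,x)=U(x)\Phi(v)U(x)^*$, for $v\in V$, are mutually local Wightman fields on $\mathcal H^\infty$. They satisfy*
$$\Phi(v)^*=\Phi(Jv),\qquad[dU(X),\Phi(v)]=\Phi(\pi(X)v).\tag{2.2}$$

*Proof.* This is the Fredenhagen–Hertel argument [FH], with $H$ in place of $P_0$. The first identity follows from $\widehat{B^*}=J\hat B$.

For the second, continue the relation $\Delta^{it}dU(X)\Delta^{-it}=dU(\mathrm{Ad}(m_{it})X)$ analytically. This gives $\widehat{[dU(X),Z_t]}=\pi(X)\hat Z_t$. The operator $e^{t'H}\pi(X)e^{-tH}$ is uniformly bounded for fixed $t'$ and $t\ge t'+1$. So Proposition 2.3 allows us to pass to the limit.

Let $f$ be a Schwartz function with values in $\Pi_E\mathcal H$. The translations are polynomially bounded on each $\mathrm{Dom}\,H^n$. Hence $(1+H)^{-k}\Phi(f)(1+H)^{-k}$ is bounded, continuously in $f$. By (2.2), $[H,\Phi(f)]=\Phi(f')$, where $f'$ arises from $f$ by a differential operator with polynomial coefficients and again takes values in $\Pi_E\mathcal H$. Iterating this identity shows that $\Phi(f)$ maps $\mathcal H^\infty$ continuously into itself. Covariance follows from (2.2).

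Finally, let $f$ and $g$ have compact, spacelike separated supports. Their smeared approximants from Lemma 2.5 commute for large parameters, and converge as forms on $\mathcal H^\infty$. Taking the two limits one after the other gives $[\Phi(f),\Phi(g)]=0$. ∎

### 2.3. Correlation functions and operadic products

An *insertion* is a symbol $gv$ with $g\in G_E$ and $v\in V$, subject to $(gq)v=g(\pi(q)v)$ for $q\in Q$. It is located at $g(0)$, and we call $g$ its *frame*. The insertion $T_xv$ stands for the field $\Phi(v)$ at the Euclidean point $x$.

Wightman theory provides symmetric, real analytic Schwinger functions $\mathcal C(\mathbf a)$ for finite lists $\mathbf a$ of insertions at distinct points [SW, OS]. By (2.2) they are infinitesimally $G_E$-invariant. The set of $g\in G_E$ sending none of the points to $\infty$ is connected, because its complement has codimension $d$. So $\mathcal C$ extends to a $G_E$-invariant function of insertions in $S^d$, as in [LM].

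Let $\theta$ be the reflection $\tau\mapsto-\tau$, and put $\overline{gv}=(\theta g\theta)Jv$. For $\mathbf a$ in $\{\tau>0\}$, Wightman theory also provides real analytic vectors $\Psi(\mathbf a)\in\mathcal H$ with
$$\langle\Psi(\mathbf b),\Psi(\mathbf a)\rangle=\mathcal C(\overline{\mathbf b},\mathbf a),\qquad\langle\Psi(\mathbf b),\Phi(v)\Psi(\mathbf a)\rangle=\mathcal C(\overline{\mathbf b},1v,\mathbf a).\tag{2.3}$$
For $\mathbf a$ in $\mathbb D$, put $|\mathbf a\rangle=\Psi(c\,\mathbf a)$.

**Lemma 2.7.** *We have $|r^Dk\,\mathbf a\rangle=r^H\pi(k)|\mathbf a\rangle$ for $0<r\le1$ and $k\in\mathrm{SO}(d)$. Moreover $|1v\rangle=v$.*

*Proof.* Pair the first identity with an eigenvector of $H$. It is then the integrated form of (2.2).

For the second, let $w\in V$ and consider $\langle w,\Delta^\zeta Z_t\Omega\rangle$ in the strip $0\le\mathrm{Re}\,\zeta\le\frac14$. On the right edge these functions converge uniformly to $\langle w,\Delta^{\zeta-1/4}v\rangle$. On the left edge they converge to $\langle w,\Delta^\zeta\Phi(v)\Omega\rangle$, with error $O(e^{-t+C|\zeta|})$. By the three lines theorem they converge in the strip.

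The limit has the same boundary values on the left edge as the holomorphic function $\langle w,\Psi(m_\zeta v)\rangle$, so the two agree. Put $\zeta=\frac14$. ∎

Let $I=c^{-1}\theta c$ be the inversion in the unit sphere, and put $\iota=I\theta\in G_E$. Then
$$\langle\mathbf b|\mathbf a\rangle=\mathcal C(\mathbf b^\dagger,\mathbf a),\qquad(gv)^\dagger=(Ig\theta)Jv.$$
By invariance, for $f\in G_E$ and $\mathbf b$ outside $f\overline{\mathbb D}$ there is a vector $\xi\in\mathcal H$ such that
$$\mathcal C(\mathbf b,f\mathbf a)=\bigl\langle\xi,|\mathbf a\rangle\bigr\rangle\qquad\text{for all }\mathbf a\text{ in }\mathbb D.\tag{2.4}$$

Let $A$ be the span of the vectors $|\mathbf a\rangle$. By (2.4), an element $y\in A$ can be inserted in a ball $f\mathbb D$. We write $fy$ for this insertion. Correlation functions are separately continuous in such insertions for the norm of $\mathcal H$. In particular, a multilinear bound proved on $V$ extends to $A$. The formula
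$$\rho_n(f_1,\dots,f_n)\bigl(|\mathbf a_1\rangle,\dots,|\mathbf a_n\rangle\bigr)=|f_1\mathbf a_1,\dots,f_n\mathbf a_n\rangle$$
is therefore well defined. It makes $A$ a $\mathbb{CE}_d$-algebra with vacuum vector $\Omega$.

The group $\mathbb G_d$ commutes with $I$, so it acts isometrically. If $f\overline{\mathbb D}\subset\mathbb D$, then $f\in\mathbb G_d\,r^D\,\mathbb G_d$ for some $r<1$ [Mo1, §1.2]. So $\rho_1(f)$ is a contraction.

### 2.4. Boundedness of the products

Write a frame with $|g(0)|=r>0$ as $g=r^Dk\,c^{-1}q$, with $k\in\mathrm{SO}(d)$ and $q\in Q$. Put
$$Y(gv)=\pi(k)\Phi(\pi(q)v)\pi(k)^*.$$
Let $g_1v_1,\dots,g_nv_n$ have radii $1>r_1>\dots>r_n>r$, and write $Y_i=Y(g_iv_i)$. Applying (2.3) and Lemma 2.7 repeatedly gives, for $y\in A$,
$$|g_1v_1,\dots,g_nv_n,r^Dy\rangle=r_1^H\,Y_1\,(r_2/r_1)^H\,Y_2\cdots Y_n\,(r/r_n)^Hy.\tag{2.5}$$

By (2.1) and the contractivity of $\rho_1$,
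$$\|e^{-sH}Y(gv)e^{-sH}\|\le\|e^{tH}v\|\qquad\text{if}\quad s^{-\kappa D}q\,e^{-tD}\,\overline{\mathbb D}\subset\mathbb D.\tag{2.6}$$

**Proposition 2.8.** *Let $f\overline{\mathbb D}\subset\mathbb D$, and let the points $g_j(0)$ be distinct and lie in $\mathbb D\setminus f\overline{\mathbb D}$. There is $t$, depending only on the frames, such that*
$$\bigl\||g_1v_1,\dots,g_nv_n,fy\rangle\bigr\|\le\|y\|\prod_j\|e^{tH}v_j\|.$$

*Proof.* Enlarge $f\mathbb D$ slightly to a generic ball, and centre it at $0$ by an element of $\mathbb G_d$. The radii of the insertions are then distinct. Apply (2.5) and (2.6), with $2s$ at most the smallest logarithmic gap. ∎

*Proof of Theorem A.* Part (2) is (2.1) with $s=\frac12$.

For (1), consider points $x$ in the shell $\frac34\le|x|\le\frac78$. If the hyperbolic distances from $x$ to $x_i$ and $x_j$ differ by at most $\eta\sigma$, then $x$ lies within $C\eta$ of the bisector of $x_i$ and $x_j$. These points have volume at most $C_d\eta$. So there is an $x$ for which all the differences exceed $\sigma/(C_dn^2)$.

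Move this $x$ to $0$ by an element $h\in\mathbb G_d$. The points $h(x_i)$ then have logarithmic radial gaps at least $2s=\sigma/(C_d'n^2)$. The $Q$-components of the frames $hT_{x_i}$ lie in a fixed compact set. Hence (2.5) and (2.6) give the contraction bound as soon as $r_i\le s^\kappa/C_d''$. This holds when $\kappa_d$ is large.

Since the assumption on the radii is strict, the bound persists with $\|e^{-tH}a_i\|$ in place of $\|a_i\|$ for some $t>0$. Expand in an eigenbasis and use the Cauchy–Schwarz inequality. The norm on $\mathcal H^{\hat\otimes n}$ is then at most $(\mathrm{Tr}\,e^{-2tH})^{n/2}$. ∎

## 3. Left Kan extension on Schottky manifolds

A state involves arbitrarily many insertions, and they may fill the necks. The constant $t$ of Proposition 2.8 deteriorates with their number, so Theorem A does not suffice. In Sections 3.1 and 3.2 we bound a pair of pants at a fixed separation in the presence of any further insertions. Section 3.3 carries out the sewing.

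We call the further insertions *spectators*. Their frames are fixed, and their vectors satisfy $\|e^{tH}w\|\le1$, where $t$ is large in terms of all the frames. Constants $C$ may depend on the frames but not on the vectors.

### 3.1. A Hölder inequality with spectators

**Lemma 3.1.** *Let $g_i=T_{x_i}r_i^D$, for $i=1,2,3$, define disjoint closed balls centred on the hyperplane $\{\tau=0\}$. Let $\mathbf b$ be spectators in $\mathbb R^d$, off these balls and off the hyperplane. If $\sum1/p_i=\frac12$ and all $p_i$ are finite, then*
$$|\mathcal C(g_1v_1,g_2v_2,g_3v_3,\mathbf b)|\le C\prod_i\|v_i\|_{p_i}\qquad(v_i\in V).$$

*Proof.* Write $\mathbf b=(\overline{\mathbf b_+},\mathbf b_-)$, with $\mathbf b_\pm$ in $\{\tau>0\}$, and put $\Psi_\pm=\Psi(\mathbf b_\pm)$. The maps $g_i$ also act on Minkowski space, and the diamonds $g_iO$ are mutually spacelike. We first prove the bound for bounded operators in these diamonds.

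Normalize $g_1=1$. By (2.3) and (2.4), there are vectors $\xi_\pm$ with
$$\langle\Psi_\pm,\Phi(v)\Psi_\pm\rangle=\langle\xi_\pm,v\rangle\qquad(v\in V).$$
Proposition 2.8 gives $\|\xi_\pm\|\le C$. By Proposition 2.3, for $B\in\mathcal M$ and large $t$,
$$\langle\Psi_\pm,\delta_t(B)\Psi_\pm\rangle=\langle\xi_\pm,e^{-tH}\hat B\rangle.$$
The left side equals $\langle B\rangle_{\Psi(e^{tD}\mathbf b_\pm)}$. So both sides are real analytic for $t>0$, and the identity extends to $t=0$.

In the notation of Appendix A, this says that $\Psi_\pm\Psi_\pm^*=\varrho^{1/4}\xi_\pm\varrho^{1/4}$ with $\xi_\pm\ge0$. By polar decomposition, $\Psi_\pm=\varrho^{1/4}\chi_\pm$ with $\chi_\pm\in L^4(\mathcal M)$ of bounded norm. An element $X\in\mathcal M'$ acts by right multiplication, so Hölder's inequality gives
$$|\langle\Psi_+,BX\Psi_-\rangle|\le C\|\hat B\|_2\|X\|.$$

Thus the form $\langle\Psi_+,B_1B_2B_3\Psi_-\rangle$, with $B_i\in\mathcal A(g_iO)$, is bounded on $\mathcal L^2\times\mathcal L^\infty\times\mathcal L^\infty$ and on its permutations. By multilinear interpolation [BL, §4.4], it is bounded on $\mathcal L^{p_1}\times\mathcal L^{p_2}\times\mathcal L^{p_3}$.

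The same argument applies to slightly larger balls, and inclusions of algebras are contractive for the norms $\|\cdot\|_p$. The bound therefore survives small independent Minkowski translations of the $B_i$. Take for $B_i$ the approximants of Lemma 2.5, smeared over such translations with smooth probability densities. Pass to the three limits one after the other. Finally let the densities tend to delta functions. This is allowed because the Wightman functions are holomorphic near the given Euclidean configuration. ∎

### 3.2. Annuli with insertions

Fix $t_*$ so that Lemma 2.1 holds with $m=10$, and put $L=22t_*$. This is an absolute constant.

Let $\mathbf a$ be $l$ spectators with distinct radii in $(e^{-L},1)$. They divide this interval into gaps, numbered $0,\dots,l$ from the inside. Let $2s_j$ be the logarithmic length of the $j$-th gap, and let $r_j$ be its geometric midpoint. Put
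$$K_0=e^{-s_0H},\qquad K_j=e^{-s_jH}Y_je^{-s_{j-1}H},\qquad K_{l+1}=e^{-s_lH},$$
where $Y_j$ is the operator of the $j$-th spectator. Define $N_j=K_{l+1}\cdots K_{j+1}$ and $N=N_0K_0$. By (2.5),
$$Nv=|e^{-LD}v,\mathbf a\rangle,\qquad N_jw=|r_j^Dw,\mathbf a_{>j}\rangle,$$
where $\mathbf a_{>j}$ consists of the spectators outside the radius $r_j$. By Proposition 2.2, we can choose $q>2$ so that $e^{-s_lH/2}$ maps $\mathcal H$ boundedly into $\mathcal L^q$.

**Lemma 3.2.** *Let $p<\infty$, and let $v\in V$ be a unit vector. For every integer $E\ge0$ there are $w_0^E,\dots,w_l^E\in V$ such that*
$$\|w_j^E\|_p\le Ce^{LE/10},\qquad\Bigl\|Nv-\sum_jN_jw_j^E\Bigr\|_q\le Ce^{-LE/2}.$$
*For all large $E$, the sum equals $Nv$.*

*Proof.* We split according to the first gap in which the energy is at most $E$. Put $y_{-1}=v$, and define
$$z_j=\Pi_EK_jy_{j-1},\qquad y_j=(1-\Pi_E)K_jy_{j-1}.$$
Then $\|z_j\|\le C$ and $Nv=K_{l+1}y_l+\sum_jN_jz_j$.

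In the term $K_{l+1}y_l$, the $j$-th gap contributes
$$e^{-s_jH/2}\cdot e^{-s_jH}(1-\Pi_E)\cdot e^{-s_jH/2}.$$
The middle factor has norm at most $e^{-s_jE}$. The outer factors control the operators $Y_j$ by (2.6), and the last one maps into $\mathcal L^q$. Since $\sum s_j=L/2$, we get $\|K_{l+1}y_l\|_q\le Ce^{-LE/2}$.

Apply Lemma 2.1 to $e^{t_*H}z_j$, with $\lambda=e^{(L/2+t_*)E/10}$. We obtain $B_j$ with
$$\|B_j\|\le Ce^{LE/10},\qquad\|z_j-\hat B_j\|\le Ce^{-LE/2}.$$
By Lemma 2.4, approximate $\hat B_j$ in $\mathcal L^p$ by a vector $w_j^E\in V$. The operators $N_j:\mathcal H\to\mathcal L^q$ are bounded, which gives the estimates.

Once $e^{LE/10}\ge\|K_0v\|_p$, take instead $w_0^E=K_0v$ and let the other vectors be zero. ∎

**Proposition 3.3.** *Put $\epsilon_0=e^{-L}/8$. Let $f_1,f_2,f_3\in G_E$ define $\epsilon_0$-separated balls, and let $\mathbf b$ be any spectators outside their closures. Then*
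$$|\mathcal C(f_1v_1,f_2v_2,f_3v_3,\mathbf b)|\le C\|v_1\|\|v_2\|\|v_3\|.$$

*Proof.* After a small Möbius transformation, no spectator is at $\infty$. Choose generic frames $g_i=T_{x_i}r_i^D$ such that the balls $g_i\overline{\mathbb D}$ are disjoint and $f_i\overline{\mathbb D}\subset g_ie^{-LD}\mathbb D$. By genericity we may assume the following:

- The spectators avoid a hyperplane through $x_1,x_2,x_3$. We move this hyperplane to $\{\tau=0\}$.
- The spectators have distinct distances from each $x_i$, and none lies on the boundary of $g_i\mathbb D$ or of $g_ie^{-LD}\mathbb D$.

Proposition 2.8 absorbs the spectators inside $g_ie^{-LD}\mathbb D$. So we may assume that $f_i=g_ie^{-LD}$ and that the $v_i$ are unit vectors in $V$.

Let $\mathbf b_0$ be the spectators outside the three large balls. For $y_i\in A$, put
$$F(y_1,y_2,y_3)=\mathcal C(g_1y_1,g_2y_2,g_3y_3,\mathbf b_0).$$
Let $N^{(i)}$ and $N_j^{(i)}$ be the operators of the three annuli. We must bound $F(N^{(1)}v_1,N^{(2)}v_2,N^{(3)}v_3)$.

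Choose one $q>2$ that works for all three annuli, and define $p$ by $\frac1q+\frac2p=\frac12$. Apply Lemma 3.1 to the first large ball and to the balls of relative radii $r_j$ and $r_k$ in the other two annuli. This gives
$$|F(y,N_j^{(2)}w,N_k^{(3)}w')|\le C\|y\|_q\|w\|_p\|w'\|_p.\tag{3.1}$$
The bound holds first for $y\in V$. It extends to $y\in A\cap\mathcal L^q$ by Lemma 2.4 and (2.4). The permuted inequalities hold as well.

By Lemma 3.2, taking successive differences writes $N^{(i)}v_i$ as a finite sum $\sum_Ey_i^E$. Each term satisfies $\|y_i^E\|_q\le Ce^{-LE/2}$. Each also has the form $\sum_jN_j^{(i)}w_j$ with $\|w_j\|_p\le Ce^{LE/10}$.

In the term $F(y_1^{E_1},y_2^{E_2},y_3^{E_3})$, use (3.1) with the norm $\|\cdot\|_q$ on the argument whose index $E_i$ is largest. The sum of all terms is then at most
$$C\sum_{E\ge0}(E+1)^2e^{-LE/2+LE/5}<\infty.\qquad∎$$

### 3.3. Sewing

Describe $M$ by frames $f_h\in G_E$, one for each half-edge $h$. The balls $f_h\mathbb D$ are removed, and an edge $(h,h')$ is glued by $f_{h'}\,\iota\,f_h^{-1}$. We call the glued spheres *seams*. Lengthening the necks by $s$ means replacing every $f_h$ by $f_he^{-sD/2}$.

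An insertion in $M$ is defined as before, with a germ of a conformal chart as its frame. Let $(e_m)$ be an orthonormal eigenbasis of $H$, with eigenvalues $E_m$. For insertions $\mathbf b$ off the seams, put
$$\chi(\mathbf b)=\sum\ \prod_{\text{vertices }x}\mathcal C(f_{h_1}e_{h_1},f_{h_2}e_{h_2},f_{h_3}e_{h_3},\mathbf b_x).\tag{3.2}$$
Here $h_1,h_2,h_3$ are the half-edges at $x$, and $\mathbf b_x$ is the part of $\mathbf b$ in the corresponding piece. For each edge, the pair $(e_h,e_{h'})$ runs over the pairs $(e_m,Je_m)$.

*Proof of Theorem B.* **Convergence.** Being $\epsilon_0$-separated is an open condition. So Proposition 3.3 applies to the frames $f_he^{sD}$ for some small $s>0$. Each term of (3.2) is therefore at most $C\prod_{\text{edges}}e^{-2sE_m}$. The trace class assumption gives absolute convergence.

**Moving a seam.** For small $s>0$, replace $(f_h,f_{h'})$ by $(f_he^{sD},f_{h'}e^{-sD})$. This does not change $M$, but the insertions $\mathbf a$ in a thin annulus pass from one vertex to the other. Let $N$ and $N'$ be the operators of this annulus as seen from its two sides.

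The two versions of (3.2) contract the same bounded multilinear forms, with the tensors
$$\sum_mNe_m\otimes Je_m\qquad\text{and}\qquad\sum_me_m\otimes N'Je_m$$
on this edge. Both sums converge in the projective tensor norm, by Proposition 2.8 and the trace class assumption. By $G_E$-invariance, the coefficient of $e_k\otimes Je_l$ in both is
$$\mathcal C(\iota Je_k,\,e^{-sD}e_l,\,\mathbf a).$$
So the two versions agree. Hence $\chi$ is defined for all insertions at distinct points of $M$.

**Analyticity.** Fix frames $g_j$. For large $t$, the bound above shows that $\chi(g_1e^{-tD}y_1,\dots,g_ne^{-tD}y_n)$ is a bounded multilinear form in $y_j\in A$. For $k_j\in G_E$ near the identity, the insertion $g_jk_jv_j$ corresponds to $y_j=|e^{tD}k_jv_j\rangle$. This vector depends analytically on $k_j$. So $\chi$ is real analytic in the frames.

**The state.** For conformal embeddings $f_i:\overline{\mathbb D}\to M$ with disjoint images, put
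$$\chi_M(f_1,\dots,f_n)\bigl(|\mathbf a_1\rangle,\dots,|\mathbf a_n\rangle\bigr)=\chi(f_1\mathbf a_1,\dots,f_n\mathbf a_n).$$
We check that this is well defined. Suppose that $\sum c_k|\mathbf a_k\rangle=0$, and let $\mathbf b$ lie outside $f_1\overline{\mathbb D}$. The function $\sum c_k\chi(f_1r^D\mathbf a_k,\mathbf b)$ is analytic for $0<r\le1$. For small $r$ the disk $f_1r^D\mathbb D$ lies in one piece, after moving a seam if necessary. The function then vanishes by (2.4). So it vanishes at $r=1$.

Compatibility with $\rho$ and with permutations holds by construction. Thus $\chi_M$ is a state.

**The partition function.** For $M_s$, the series $\chi(\emptyset)$ is a Dirichlet series in $s$. It converges absolutely on a neighbourhood of $[0,\infty)$. Its constant term is $1$, because $\ker H=\mathbb C\Omega$. It is therefore analytic, tends to $1$, and has finitely many zeros in $[0,\infty)$. Away from these zeros, $\chi_{M_s}$ is a nonzero functional on $\mathrm{Lan}_A(M_s)$. ∎

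## Appendix A. Noncommutative $L^p$-spaces

Identify $\mathcal H$ with Haagerup's space $L^2(\mathcal M)$ [Te]. Then $\Omega=\varrho^{1/2}$, the cone $\mathcal P$ is $L^2(\mathcal M)_+$, and $\hat B=\varrho^{1/4}B\varrho^{1/4}$. For $2\le p\le\infty$, put
$$\mathcal L^p=\varrho^{\frac14-\frac1{2p}}L^p(\mathcal M)\,\varrho^{\frac14-\frac1{2p}}\subset\mathcal H,$$
with the norm $\|\cdot\|_p$ transported from $L^p(\mathcal M)$. So $\mathcal L^2=\mathcal H$ and $\|\hat B\|_\infty=\|B\|$. These spaces decrease in $p$ and form a complex interpolation scale [Ko]. In particular,
$$\|\hat B\|_p\le\|B\|^{1-2/p}\|\hat B\|^{2/p}.\tag{A.1}$$

Let $\frac1q=\frac12-\frac1p$ with $p\geq2$, and write $u=\varrho^{1/2p}a\varrho^{1/2p}$ and $w=\varrho^{1/2p}b\varrho^{1/2p}$. Then
$$\langle u,Bw\rangle=\mathrm{tr}(\varrho^{1/p}a^*\varrho^{1/2p}B\varrho^{1/2p}b).$$
Hölder's inequality gives
$$|\langle u,Bw\rangle|\le\|u\|_q\|\hat B\|_p\|w\|_q.\tag{A.2}$$

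Relative entropy is bounded by the sandwiched Rényi divergence of order two [BST]. Explicitly,
$$S_\psi(\mathcal M)\le\log\|f\|^2\qquad\text{if }\langle B\rangle_\psi=\langle f,\hat B\rangle\text{ for all }B\in\mathcal M.\tag{A.3}$$

The following truncation is an $L^2$-version of a lemma of Datta and Renner [DR].

**Lemma A.1.** *Let $y,r\in\mathcal P$ satisfy $y\le\lambda\Omega+r$ and $\|r\|\le\lambda$. Then there is $B\in\mathcal M$ with $0\le B\le\lambda$ and $\|y-\hat B\|\le3(\lambda\|r\|)^{1/2}$.*

*Proof.* In $L^4(\mathcal M)$, put $a=(\lambda\varrho^{1/2}+r)^{1/2}$ and $b=\lambda^{1/2}\varrho^{1/4}$. Since $0\le y\le a^2$, we can write $y=ama$ with $0\le m\le1$. Take $B=\lambda m$, so that $\hat B=bmb$.

By operator monotonicity of the square root, $e=a-b\ge0$. Since $r=e^2+eb+be$, we have
$$\mathrm{tr}(e^2r)=\mathrm{tr}(e^4)+2\,\mathrm{tr}(e^3b)\ge\mathrm{tr}(e^4).$$
Hence $\|e\|_{L^4}^2\le\|r\|$, and
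$$\|ama-bmb\|\le\|e\|_{L^4}\bigl(\|a\|_{L^4}+\|b\|_{L^4}\bigr)\le3(\lambda\|r\|)^{1/2}.\qquad∎$$
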